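# Classification of pure multi-bubble equivariant wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k\ge3$ and every number $J$ of bubbles, we classify the forward-global $k$-equivariant wave maps $\mathbb R^{1+2}\to\mathbb S^2$ that emit no radiation. The signs of the bubbles alternate, the scales obey universal power laws, and up to scaling and target symmetries the solutions are in bijection with $\mathbb R^{J-1}$. We also prove that for every $k\ge2$ there is exactly one non-scattering degree-zero solution of threshold energy, up to symmetries.

## 1. Introduction

We study finite-energy solutions of
$$\mathcal R(\psi):=\psi_{tt}-\Delta\psi+r^{-2}f(\psi)=0,\qquad \Delta=\partial_r^2+r^{-1}\partial_r,\quad f=V',\quad V(\psi)=\tfrac{k^2}2\sin^2\psi .$$
The conserved energy is $E=\int_0^\infty(\frac12\psi_t^2+\frac12\psi_r^2+r^{-2}V(\psi))\,r\,dr$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to $L^2(r\,dr)$. Put $\|h\|_H^2=\|h_r\|^2+k^2\|h/r\|^2$, so that $\|h\|_\infty\lesssim\|h\|_H$, and write $h_\lambda=h(\cdot/\lambda)$. We normalize the harmonic map to vanish at infinity:
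$$Q=2\arctan r^{-k},\qquad W=-rQ'=k\sin Q,\qquad \kappa=\|W\|^2=\frac{2\pi}{\sin(\pi/k)},\qquad \omega^2=\frac{8k^2}\kappa .$$

A solution on some $[T,\infty)$ is a **pure $J$-bubble** if there are $n\in\mathbb Z$, signs $\iota_j$ and continuous scales $\lambda_j(t)>0$ such that
$$\Big\|\psi-n\pi-\sum_{j=1}^J\iota_jQ_{\lambda_j}\Big\|_H+\|\psi_t\|+\sum_{j=2}^J\frac{\lambda_j}{\lambda_{j-1}}\to0\qquad(t\to\infty).$$
By soliton resolution [JL4], these are exactly the nonconstant forward-global solutions with zero radiation.

### Previous results

**Theorem A** (Jendrej–Lawrie [JL1]). *Let $k\ge2$. A solution in $H\times L^2$ with $E=2E(Q)$ is global. Either it scatters in both time directions, or it scatters in one and is a pure two-bubble in the other. In the second case the outer scale has a positive limit and the inner scale tends to $0$.*

Jendrej [J] constructed two-bubbles for $k\ge3$ and for the Yang–Mills analogue of $k=2$. Jendrej and Lawrie [JL2, JL3] proved their uniqueness for $k\ge4$. They expected the same for $k=2,3$, and noted that $k=2$ is the more delicate case.

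Hwang and Kim [HK] constructed a pure $J$-bubble for every $k\ge3$ and every $J$. To my knowledge, no classification of the signs, the rates or the solutions was known for any $J\ge3$. Related classifications exist for the harmonic map heat flow [KM] and for kink clusters [JL5].

### New results

For $k\ge3$ put
$$s_j=\Big(\frac k{k-2}\Big)^{j-1},\qquad \alpha_j=s_j-1,\qquad \bar\lambda_j(t)=\gamma_jt^{-\alpha_j},$$
where $\gamma_1=1$ and $\omega^2\gamma_j^{k-2}=\alpha_j(\alpha_j+1)\gamma_{j-1}^k$. These are the scales in [HK]. Define $\beta_j\ge0$ by
$$\beta_j(\beta_j+1)=(k-1)\alpha_j(\alpha_j+1).$$
Then $\beta_1=0$ and $\beta_2=\alpha_2+1$. Since $d\beta/d\alpha>1$, the differences $\beta_j-\alpha_j$ increase strictly.

**Theorem 1.** *Let $k\ge3$ and $J\ge1$. There are $\delta>0$ and pure $J$-bubbles*
$$U^c=\sum_{j=1}^J(-1)^{j-1}Q_{\mu_j^c}+u^c,\qquad c=(c_2,\dots,c_J)\in\mathbb R^{J-1},$$
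*with the following properties.*

1. *$\mu_j^c=\gamma_jt^{-\alpha_j}(1+O(t^{-\delta}))$ and $\|u^c\|_H+\|\partial_tU^c\|=O(t^{-1})$.*
2. *If $i$ is the first index with $c_i\ne c_i'$, then*
$$\mu_i^c-\mu_i^{c'}=(c_i-c_i'+o(1))t^{-\beta_i},\qquad\|u^c-u^{c'}\|_H=O(t^{-\beta_i-1}).$$
3. *Every pure $J$-bubble equals $n\pi+\iota\,U^c(t/a,r/a)$ for large $t$, for unique $n\in\mathbb Z$, $\iota=\pm1$, $a>0$ and $c\in\mathbb R^{J-1}$.*

**Theorem 2.** *For every $k\ge2$ there is a global solution $U$ of energy $2E(Q)$ that scatters as $t\to-\infty$ and satisfies*
$$\|U-Q+Q_{\lambda(t)}\|_H+\|U_t\|\to0\qquad(t\to\infty).$$
*Here $\lambda=\gamma_2t^{-2/(k-2)}$ if $k\ge3$, and $\lambda=e^{-4t/\sqrt\pi}$ if $k=2$. Every solution in $H\times L^2$ of energy $2E(Q)$ either scatters in both directions or equals $\pm U(\pm(t-t_0)/a,\,r/a)$, with independent signs, $t_0\in\mathbb R$ and $a>0$.*

Theorem 1 is new for every $J\ge3$ and for $(k,J)=(3,2)$. Theorem 2 is new for $k=2,3$, and settles the uniqueness question of [JL1] in the whole range of that paper. We do not treat $k=1$ (see [R]), or $k=2$ with $J\ge3$.

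### Method

The inner bubbles carry far less interaction energy than the outer ones, so energy conservation alone does not control them. We therefore work from the outside in. At stage $m$ we subtract an exact $m$-bubble solution, and the relative energy then determines the next bubble. The critical terms of indefinite sign, treated in [JL1] by virial corrections, are shown to vanish on time average.

The order-by-order construction in §3 is in the spirit of [KST]. The removal of decaying modes follows the strategy of [DM]. The corrected scale in §6 comes from [JL1].

Throughout, $t$ is large and $\delta>0$ denotes small constants depending only on $k$ and $J$.

## 2. Preliminaries

Let $k\ge2$ and $\lambda_1\gg\dots\gg\lambda_J$. Put
$$Q_j=Q_{\lambda_j},\quad W_j=W_{\lambda_j},\quad \mathcal Q=\mathcal Q(\lambda)=\sum\iota_jQ_j,\quad Y_j=\partial_{\lambda_j}\mathcal Q=\iota_jW_j/\lambda_j,$$
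$$d_j=(\lambda_j/\lambda_{j-1})^{k/2},\qquad \varepsilon_j=-\iota_j\iota_{j-1},\qquad L_\Phi=-\Delta+r^{-2}f'(\Phi),$$
with $d_1=d_{J+1}=0$. An index $j\ge2$ is *attractive* if $\varepsilon_j=1$. Recall that $L_Q\ge0$ and $\ker L_Q=\mathbb RW$. Also $\langle Y_j,\partial_{\lambda_j}Y_j\rangle=0$.

For $j<l$, the bound $W\approx\min(r^k,r^{-k})$ gives
$$\begin{gathered}W_jW_l\lesssim(\lambda_l/\lambda_j)^k\min(1,(r/\lambda_l)^{2k}),\qquad \int W_jW_l\frac{dr}r\lesssim d_l^2|\log d_l|,\\ \langle|Y_j|,|Y_l|\rangle\lesssim g_{jl}=g_{lj}:=(\lambda_l/\lambda_j)^{k-1}.\end{gathered}\tag{2.1}$$
We use these together with
$$|f(a+b)-f(a)-f(b)|\lesssim|\sin a\sin b|,\qquad |f'(a+b)-f'(a)|\lesssim|\sin b|.\tag{2.2}$$
The resulting bounds persist under derivatives $\lambda_j\partial_{\lambda_j}$, because $|(\lambda\partial_\lambda)^nQ_\lambda|\lesssim W_\lambda$ for $n\ge1$.

Taylor's formula, and integration by parts in $f(Q)=(r\partial_r)^2Q$, give
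$$V(A+B)-V(A)-V(B)-f(A)B-f(B)A+k^2AB=O(A^2B^2),\tag{2.3}$$
$$\int(f(Q)-k^2Q)r^k\frac{dr}r=-4k,\qquad\int(f(Q)-k^2(Q-\pi))r^{-k}\frac{dr}r=4k.\tag{2.4}$$

**Lemma 2.1.** *$E(\mathcal Q)=JE(Q)+\sum_{j\ge2}\Theta_j(\lambda_1,\dots,\lambda_j)$, where*
$$\Theta_j=-8k\varepsilon_jd_j^2+O\big(d_j^4|\log d_j|+d_j^2d_{j-1}^2|\log d_{j-1}|\big).$$
*The error bound persists under derivatives $\lambda_l\partial_{\lambda_l}$.*

*Proof.* Let $A=\sum_{l<j}\iota_l(Q_l-\pi)$, $B=\iota_jQ_j$ and $\Theta_j=E(A+B)-E(A)-E(B)$. Integration by parts and (2.3) give
$$\Theta_j=\int\big[(f(A)-k^2A)B+O(A^2B^2)\big]\frac{dr}r.$$
We have $|A|\lesssim\min(1,(r/\lambda_{j-1})^k)$ and $|f(A)-k^2A|\lesssim|A|^3$. Replace $B$ by $2\iota_j(\lambda_j/r)^k$, with pointwise error $O((\lambda_j/r)^{2k})$. Then replace $A$ by its last summand, with error $O(\min(1,(r/\lambda_{j-2})^k))$. These replacements and the term $A^2B^2$ contribute the stated error, also after differentiation. The main term follows from (2.4). ∎

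Let $Z$ satisfy $\langle Z,W\rangle\neq0$, where either $Z\in C_c^\infty(0,\infty)$, or $k\ge3$ and $Z=W$. As the scale ratios tend to zero,
$$\langle L_{\mathcal Q}h,h\rangle\ge c\|h\|_H^2-C\sum_j\lambda_j^{-4}\langle Z_{\lambda_j},h\rangle^2,\qquad \langle L_{\mathcal Q}h,h\rangle\ge-o(1)\|h\|_H^2.\tag{2.5}$$
These standard bounds (cf. [JL4, Lemma 2.19]) follow from the one-bubble case by a slowly varying partition of unity in $\log r$.

**Lemma 2.2 (averaging).** *Let $I_n$ be compact intervals and $e_n>0$. On $I_n$, let $\lambda\in C^1$ and $(h,q)\in C(H\times L^2)$ satisfy*
$$h_t=q+c\lambda^{-1}W_\lambda+F_1,\qquad q_t+L_{Q_\lambda}h=F_2.$$
*Assume, uniformly on $I_n$, that:*

- *$\lambda=o(|I_n|)$, $\lambda'=o(1)$ and $\|h\|_H+\|q\|+|c(t)|=O(e_n)$;*
- *$\lambda^{-2}|\langle Z_\lambda,h\rangle|+\lambda^{-1}|\langle W_\lambda,q\rangle|=o(e_n)$;*
- *for each $R$, both $F_1$ and $\lambda F_2$ are $o(e_n)$ in $L^2(\lambda/R<r<R\lambda)$.*

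*Then*
$$\int_{I_n}\Big(\int W_\lambda h^2\frac{dr}r+\lambda^{-2}\langle Z_\lambda,q\rangle^2\Big)dt=o(|I_n|e_n^2).$$

*Proof.* Fix $T$. Divide $I_n$ into consecutive intervals $[t,t+T\lambda(t)]$ and a remainder of length $o(|I_n|)$. Take one such interval for each $n$, rescale it to $[0,T]$, and divide $(h,q)$ by $e_n$.

By Arzelà–Ascoli, along a subsequence $(h,q)$ converges weakly in $H\times L^2$ at every time, and $h$ converges locally uniformly. The integrand converges, since it is a compact quadratic form. The limit is bounded independently of $T$ and satisfies
$$h_t=q+cW,\qquad q_t=-L_Qh,\qquad\langle Z,h\rangle=\langle W,q\rangle=0.$$
Here we use that $C_c^\infty(0,\infty)$ is dense in $H$.

The operator $\sqrt{L_Q}$ maps $H$ boundedly into $W^\perp\subset L^2$. By (2.5), it is bounded below on $\{\langle Z,h\rangle=0\}$. Thus $\phi=q+i\sqrt{L_Q}\,h$ controls $(h,q)$, and $\phi(t)=e^{it\sqrt{L_Q}}\phi(0)$.

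The potential in $L_Q$ is $O(r^{-2})$, so $L_Q$ has no positive eigenvalues. Its spectrum on $W^\perp$ is therefore continuous. The RAGE theorem [RS, Theorem XI.115] says that, for compact $K$,
$$\sup_{\phi\perp W,\ \|\phi\|\le1}\frac1T\int_0^T\|Ke^{it\sqrt{L_Q}}\phi\|^2dt\to0\qquad(T\to\infty).$$
Sum over the subintervals, let $n\to\infty$, and then let $T\to\infty$. ∎

We also use the usual doubling argument (cf. [PQS]).

**Lemma 2.3.** *Let $M\ge0$ be continuous and $tM(t)$ unbounded. There are $t_n\to\infty$ with $t_nM(t_n)\ge n^2/2$ such that $M(t)\le2M(t_n)$ for $|t-t_n|\le n/M(t_n)$.*

*Proof.* Start at a point $t$ with $tM(t)\ge n^2$. Whenever the conclusion fails, move to a point of the window where $M$ has doubled. The total displacement is at most $2t/n$, so the process stops. ∎

## 3. Construction of towers

In §§3–5, $k\ge3$. In this section there are $m\le J$ bubbles, with $\iota_j=(-1)^{j-1}$.

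Write $F\preceq A$ if $|(t\partial_t)^nF|\le C_nA$ for all $n\ge0$. The notation $\|F\|\preceq A$ means $\|(t\partial_t)^nF\|\le C_nA$. Put
$$\varphi(\rho)=\frac{\rho^{k-1}}{1+\rho^{k+1}},\qquad\varphi_j=\varphi(r/\bar\lambda_j).$$
If $\lambda_j\approx\bar\lambda_j$ for all $j$, then $d_j\approx\bar\lambda_j/t$ for $j\ge2$, and
$$W_j\lesssim\varphi_j,\qquad r^{-2}W_jW_l\lesssim t^{-2}\varphi_l\quad(j<l),\qquad\|\varphi_j\|\approx\bar\lambda_j.\tag{3.1}$$

A pair $(\mu,u)$ is *admissible* if
$$\mu_j/\bar\lambda_j-1\preceq t^{-\delta},\qquad\|u\|_H+t^{-1}\|u\|\preceq t^{-1},\qquad u\preceq t^{-2}r^2\Big(t^{-\delta}+\sum\varphi_j\Big).\tag{3.2}$$
Its *residual* is $\mathcal R(\mathcal Q(\mu)+u)$. It is a *formal tower* if the residual is $\preceq t^{-N}$ in $L^2\cap L^\infty$ for every $N$.

### 3.1. Varying the scales

Suppose $\|u\|_\infty+t^2\|u_{tt}\|_\infty\lesssim t^{-1}$ and $|u|\lesssim r^2/t^2$. For arbitrary signs and separated scales $\lambda(t)$,
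$$M_j(\lambda):=\langle Y_j,\mathcal R(\mathcal Q+u)\rangle=\kappa\lambda_j''+\sum_{l\ne j}\langle Y_j,\iota_l\partial_t^2Q_l\rangle+\partial_{\lambda_j}E(\mathcal Q)+\Gamma_j,\tag{3.3}$$
where
$$\Gamma_j=\big\langle Y_j,\ u_{tt}+r^{-2}[f(\mathcal Q+u)-f(\mathcal Q)-f'(Q_j)u]\big\rangle.$$
The bracket is $O(|u|(|u|+\sum_{l\ne j}W_l))$, and $\|Y_j\|_{L^1}\approx\lambda_j$. Hence
$$|\Gamma_j|+|\lambda_j\partial_{\lambda_j}\Gamma_j|\lesssim\frac{\lambda_j}{t^2}\Big(\frac1t+\max_l\frac{\lambda_l}{\lambda_{l-1}}\Big),\qquad|\partial_{\lambda_l}\Gamma_j|\lesssim\frac{g_{jl}}{t^2}\quad(l\ne j).\tag{3.4}$$

Define the triangular operator
$$(\mathcal Dz)_j=z_j''-\frac{\beta_j(\beta_j+1)}{t^2}z_j+\frac{k\alpha_j(\alpha_j+1)}{t^2}\frac{\bar\lambda_j}{\bar\lambda_{j-1}}z_{j-1},$$
with $(\mathcal Dz)_1=z_1''$.

**Lemma 3.1.** *Let $\mu$ be as in (3.2), $z_j=o(\bar\lambda_j)$ and $z_j'=O(\bar\lambda_j/t)$. Put $y_j=|z_j'|+|z_j|/t$, and evaluate $Y_j$ at $\mu+z$. Then*
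$$\mathcal R(\mathcal Q(\mu+z)+u)-\mathcal R(\mathcal Q(\mu)+u)=\sum_jz_j''Y_j+O\Big(\sum_{j\le l}\frac{y_j\varphi_l}{t\bar\lambda_j}\Big),\tag{3.5}$$
$$\begin{aligned}M_j(\mu+z)-M_j(\mu)=\kappa(\mathcal Dz)_j&+O\Big(t^{-\delta}\sum_l\min\Big(1,\frac{\bar\lambda_j}{\bar\lambda_l}\Big)\Big(|z_l''|+\frac{y_l}t\Big)\Big)\\&+O\Big(\frac{\bar\lambda_j}{t^2}\sum_{l=j-1,j}\frac{z_l^2}{\bar\lambda_l^2}\Big).\end{aligned}\tag{3.6}$$
*If $(\mu,u)$ is admissible and $z$ satisfies bounds of type $\preceq$, so do the errors.*

*Proof.* We have $\iota_l\partial_t^2Q_l=\lambda_l''Y_l+\lambda_l'^2\partial_{\lambda_l}Y_l$. The $\lambda_j$-derivative of the rest of the residual is $r^{-2}(f'(\mathcal Q+u)-f'(Q_j))Y_j$. With (2.2) and (3.1), this proves (3.5).

For (3.6), use (3.3). The variations of the sum and of $\Gamma_j$ fit into the first error term, by (2.1) and (3.4). By Lemma 2.1,
$$|\partial_{\lambda_j}\partial_{\lambda_l}\Theta_n|\lesssim\frac{\bar\lambda_n^2}{t^2\bar\lambda_j\bar\lambda_l}\qquad(n\ge j,l).$$
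So the terms with $n>j$, and the error in $\Theta_j$, also fit there. What remains is the Taylor expansion of $-8k^2\lambda_j^{k-1}\lambda_{j-1}^{-k}$. The last assertion follows from Leibniz' rule. ∎

### 3.2. Removing a residual

Fix $i\in\{2,\dots,m\}$ and put $\theta_j=\min(1,\bar\lambda_i/\bar\lambda_j)$. Define four classes:
$$\begin{aligned}
F\in\mathcal F^\sigma&:\quad\|F\|_\infty+\bar\lambda_i^{-1}\|F\|\preceq t^{-\sigma-2},\\
F\in\mathcal L^\sigma&:\quad F\preceq t^{-\sigma-2}\textstyle\sum_j\theta_j\varphi_j,\\
z\in\mathcal Z^\sigma&:\quad z_j\preceq t^{-\sigma}\theta_j\bar\lambda_j,\\
g\in\mathcal G^\sigma&:\quad\|g\|_H+t^{-1}\|g\|\preceq t^{-\sigma-1}\bar\lambda_i,\quad L_0g\in\mathcal F^\sigma.
\end{aligned}$$
Then $\mathcal L^\sigma\subset\mathcal F^\sigma$, and $F\in\mathcal F^\sigma$ implies $(\langle Y_j,F\rangle)_j\in\mathcal Z^{\sigma+2}$.

In the variable $x=\log r$, the operator $r^2L_0=-\partial_x^2+k^2$ has Green function $e^{-k|x|}/2k$. Since $k>2$, for $g\in H$ we get
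$$\|g/r^2\|_\infty\lesssim\|L_0g\|_\infty,\qquad\|g/r^2\|+\|g/r\|_\infty\lesssim\|L_0g\|.\tag{3.7}$$

Let $P=\partial_t^2+L_{\mathcal Q(\bar\lambda)}$. By (3.7), adding $g\in\mathcal G^\sigma$ to $u$ changes the residual by $Pg\in\mathcal F^\sigma$, modulo $\mathcal F^{\sigma+\delta}$. By (3.5), adding $z\in\mathcal Z^\sigma$ to $\mu$ changes it by an element of $\mathcal L^\sigma$.

**Lemma 3.2.** *If an admissible pair has residual in $\mathcal F^{\sigma_0}$ and $0<\sigma<\sigma_0$, then a correction in $\mathcal Z^\sigma\times\mathcal G^\sigma$ turns it into a formal tower.*

*Proof.* Increase $\sigma$ slightly to avoid the finitely many numbers $\beta_j-\max(\alpha_i,\alpha_j)$. We raise the order of the residual in three steps. In this proof $\delta$ may also depend on a positive lower bound for $\sigma$.

*Step A: localize the residual.* Solve $g_{tt}+L_0g=-\mathcal R$ from $t=\infty$. The energy estimate and the equation give $g\in\mathcal G^\sigma$. By (3.7),
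$$r^{-2}(f'(\mathcal Q(\bar\lambda))-k^2)g\preceq t^{-\sigma-2}\min(1,\bar\lambda_i/r)\sum_jW_{\bar\lambda_j}^2 .$$
So after adding $g$, the residual lies in $\mathcal L^\sigma+\mathcal F^{\sigma+\delta}$.

*Step B: reduce its projections.* Solve $\kappa\mathcal Dz=-M(\mu)$ with $z\in\mathcal Z^\sigma$. This is a triangular system of Euler equations, nonresonant by the choice of $\sigma$. After adding $z$, the residual is still in $\mathcal L^\sigma+\mathcal F^{\sigma+\delta}$. By (3.6), now $M\in\mathcal Z^{\sigma+2+\delta}$.

*Step C: invert at each bubble.* In this step $Q_j,W_j,Y_j$ are evaluated at $\bar\lambda$. Split the $\mathcal L^\sigma$ part of the residual as $\sum G_j$, with $G_j\preceq t^{-\sigma-2}\theta_j\varphi_j$.

For $l\ne j$ we have $\langle Y_j,G_l\rangle\preceq t^{-\sigma-2-\delta}\theta_j\bar\lambda_j$. To see this, use $\varphi(\rho)\lesssim\rho^{1/2}$ if $l<j$, and $\varphi(\rho)\le\rho^{-2}$ if $l>j$. By Step B, the same bound holds for $l=j$. Modulo $\mathcal F^{\sigma+\delta}$, we may therefore assume $\langle W_j,G_j\rangle=0$.

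Let $\widetilde W=O(r^k+r^{-k})$ solve $L_Q\widetilde W=0$ with $r(W\widetilde W'-W'\widetilde W)=1$. Then
$$v_j=W_j\int_0^r\widetilde W_{\bar\lambda_j}G_j\,r'dr'-\widetilde W_{\bar\lambda_j}\int_0^rW_jG_j\,r'dr'$$
solves $L_{Q_j}v_j=G_j$. For $r\ge\bar\lambda_j$, write the last integral as $-\int_r^\infty$. This gives
$$v_j,\ r\partial_rv_j\preceq t^{-\sigma-2}\theta_jr^2\varphi_j\le t^{-\sigma-2}\theta_j\bar\lambda_j^2 .$$

Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $g_j=-\chi(r/t)v_j\in\mathcal G^\sigma$. Then $Pg_j+G_j$ consists of the following terms:

- $\partial_t^2g_j$, the cutoff commutator, and $(1-\chi(r/t))G_j$. These lie in $\mathcal F^{\sigma+1}$.
- A potential term $\preceq t^{-\sigma-2}\theta_j\varphi_j\sum_{l\ne j}W_l$. This lies in $\mathcal F^{\sigma+\delta}$, because $\varphi_j^{1/4}W_l\lesssim t^{-\delta}$ and $\|\varphi_j^{3/4}\|\approx\bar\lambda_j$.

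The new residual is thus in $\mathcal F^{\sigma+\delta}$.

The steps preserve admissibility, and the gain stays bounded below under iteration. Multiply the $n$-th correction by $1-\chi(t/T_n)$, with $T_n\to\infty$ sufficiently fast, and sum. The tails of this Borel sum have arbitrarily high order, and hence so does the final residual. ∎

### 3.3. Exact towers

**Lemma 3.3.** *Let $\Phi=\mathcal Q(\mu)+u$ be a formal tower. For each $N$ there is an exact solution $\Phi+w$ with*
$$\sum_{n\le3}\big(\|\partial_t^nw\|_H+\|\partial_t^{n+1}w\|\big)+\|w/r^2\|_\infty+\|w_t/r^2\|_\infty\lesssim t^{-N}.$$

*Proof.* We first bound the flow of $v_{tt}+L_\Phi v=0$. Write $v=\sum a_jY_j+h$ with $\langle Y_j,h\rangle=0$. From (2.1), (3.1) and (3.2),
$$\|\partial_t^nY_j\|\lesssim t^{-n},\quad\|r\partial_t^nY_j\|\lesssim t^{-n},\quad\|L_\Phi Y_j\|\lesssim t^{-2},\quad\|rL_\Phi Y_j\|\lesssim t^{-1}.$$
Let $A^2=\|h_t\|^2+\langle L_\Phi h,h\rangle+|a'|^2+|a|^2/t^2$, which is coercive by (2.5). Then
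$$h_{tt}+L_\Phi h=-\sum a_j''Y_j+O_{L^2}(A/t).$$
Pairing with $Y_j$ and differentiating the orthogonality twice gives $a''=O(A/t)$. Since $\|\Phi_t\|_\infty\lesssim1/t$, we get $|(A^2)'|\lesssim A^2/t$. So the backward flow from time $\tau$ has norm $O(\tau^C)$ on $H\times L^2$.

Multiplication by $r^{-2}\partial_t^n(f'(\Phi)-k^2)$ maps $H$ to $L^2$ with norm $O(t^C)$. Suppose $\sum_{n\le3}\|\partial_t^nF\|\le t^{-N'}$ with $N'$ large. Apply Duhamel's formula from infinity to $w_{tt}+L_\Phi w=F$ and to its time derivatives. This gives
$$|||w|||:=\sum_{n\le3}\big(\|\partial_t^nw\|_H+\|\partial_t^{n+1}w\|\big)+\sum_{n\le2}\|L_0\partial_t^nw\|\lesssim t^{C-N'},$$
with $C$ independent of $N'$.

By (3.7), $\|w_1w_2/r^2\|\lesssim\|L_0w_1\|\,\|w_2\|_H$. Hence $r^{-2}(f(\Phi+w)-f(\Phi)-f'(\Phi)w)$ and its first three time derivatives are $O(|||w|||^2)$ in $L^2$, with the corresponding bound for differences. The contraction principle gives an exact solution with $|||w|||\le t^{-N'}$, for any large $N'$.

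Finally, the equation bounds $L_0w$ and $L_0w_t$ in $L^\infty$ by $O(t^{C-N'})$. Apply (3.7). ∎

Fix $N>\beta_J+10$ and absorb $w$ into $u$. We call the resulting solution $U=\mathcal Q(\mu)+u$, together with its formal tower, an **$m$-tower**. It satisfies
$$\begin{gathered}\|\partial_t^nu\|_H+\|\partial_t^{n+1}u\|\lesssim t^{-1-n}\quad(n\le2),\\|u|+t|u_t|\lesssim t^{-2}r^2\big(t^{-\delta}+\min(1,r/\bar\lambda_m)\big).\end{gathered}\tag{3.8}$$
The static solution $Q$ is a $1$-tower.

**Proposition 3.4.** *Let $U$ be an $m$-tower.*

**Extension.** *If $m<J$, there is an $(m+1)$-tower $\widetilde U$ such that, with $\mu_{m+1}:=\bar\lambda_{m+1}$,*
$$|\tilde\mu-\mu|/t+|\tilde\mu'-\mu'|+\|\tilde u-u\|_H+\|\tilde u_t-u_t\|=O(t^{-s_{m+1}-\delta}).$$

**Mode $(i,c)$.** *For $2\le i\le m$ and $c\in\mathbb R$, there is an $m$-tower $\widetilde U$ with*
$$\tilde\mu_j-\mu_j-\delta_{ij}c\,t^{-\beta_i}\preceq t^{-\beta_i-\delta},\qquad\|\tilde u-u\|_H+\|\tilde u_t-u_t\|=O(t^{-\beta_i-1}).$$

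*Proof.* By Lemma 3.3, it suffices to work with formal towers.

For the extension, take $i=m+1$ and append a bubble at scale $\bar\lambda_i$. This adds to the residual a term $G_i\preceq t^{-2}\varphi_i$. We have $\kappa\bar\lambda_i''=8k^2\bar\lambda_i^{k-1}\bar\lambda_{i-1}^{-k}$. So (3.3), (3.4) and Lemma 2.1 give $M_i\preceq\bar\lambda_it^{-2-\delta}$.

Apply Step C to $G_i$ with $\sigma=0$. The correction is $\preceq t^{-2}r^2\varphi_i$, so it preserves admissibility. Its energy norm is $O(\bar\lambda_i^2t^{-2}\sqrt{\log t})$, and the new residual lies in $\mathcal F^\delta$. Now apply Lemma 3.2.

For the mode, let $\sigma=\beta_i-\alpha_i$. Since $\beta_j-\alpha_j$ increases strictly, $\mathcal Dz=0$ has a solution $z\in\mathcal Z^\sigma$ with
$$z_j=0\ \ (j<i),\qquad z_i=ct^{-\beta_i},\qquad z_j=\text{const}\cdot t^{-\alpha_j-\sigma}\ \ (j>i).$$
Add $z$ to $\mu$. By Lemma 3.1, Step C applies and leaves a residual in $\mathcal F^{\sigma+\delta}$. Apply Lemma 3.2. ∎

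## 4. Comparison with a tower

Let $\psi$ be a pure $J$-bubble with $n=0$, and let $0\le m\le J$. If $m\ge1$, let $U=\mathcal Q(\mu)+u$ be an $m$-tower with the same first $m$ signs as $\psi$. If $m=0$, put $U=u=0$. Set $\mu_j=0$ for $j>m$.

The matrix $(\lambda_j^{-2}\langle W_j,W_l\rangle)$ tends to $\kappa\,\mathrm{Id}$. So the implicit function theorem gives scales, asymptotic to the original ones, with
$$\psi=\Phi+h,\qquad\Phi=\mathcal Q(\lambda)+u,\qquad\langle Y_j,h\rangle=0\quad(1\le j\le J).$$
These scales are $C^2$, since $\psi_{tt}\in C(H^*)$. Differentiating the constraints shows $\lambda_j'\to0$. Put
$$z_j=\lambda_j-\mu_j,\qquad y_j=|z_j'|+|z_j|/t,\qquad y=\sum_{j\le m}y_j,$$
$$X_{\rm in}=\|h\|_H+\|h_t\|+\sum_{j>m}(d_j+|\lambda_j'|),\qquad X=X_{\rm in}+y+\sum_{j>m}\frac{\lambda_j}t.$$
When $m=0$, we set $X=X_{\rm in}$ instead.

The following observation lets us change the tower. Let $m\ge1$ and $\lambda_j\sim\bar\lambda_j$ for $j\le m$. Suppose also that $\psi=\mathcal Q(\hat\lambda)+u+\hat h$ with $\hat\lambda_j\sim\lambda_j$. Then $\lambda_j/\hat\lambda_j-1=O(\|\hat h\|_H)$, and
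$$\|\psi_t-U_t\|\lesssim X\lesssim\|\hat h\|_H+\|\psi_t-U_t\|+\sum_{j>m}\hat d_j+\sum_j\frac{|\hat\lambda_j-\mu_j|}t.\tag{4.1}$$
Indeed, $\psi_t-U_t=h_t+\sum z_j'Y_j+O_{L^2}(\sum_{j\le m}|z_j|/t)$, and $\langle Y_j,h_t\rangle=o(\|h\|_H)$.

**Proposition 4.1.** *Assume $m=0$ or $X=o(t^{-s_m})$. Let $\mathcal N_j=\int W_jh^2\,dr/r$.*

**(a)** *For $j\le m$, $|z_j''|\lesssim X/t$. There is $b_j=z_j'+O(X/t)$ with*
$$b_j'=\beta_j(\beta_j+1)t^{-2}z_j+O(S_j/t),\qquad S_j:=(t^{-\delta}+tX/\bar\lambda_j)X=o(X).$$

**(b)** *For $i>m$, there is $P_i=\lambda_i\lambda_i'+o(\lambda_iX)$ with*
$$P_i'=\sum_{j\ge i}\lambda_j'^2+\omega^2\varepsilon_id_i^2+O\Big(\sum_{j\ge i}\mathcal N_j\Big)+o(X^2).$$

**(c)** *There is a function $\mathcal E$ with*
$$\mathcal E=\tfrac12\|h_t\|^2+\tfrac12\langle L_{\mathcal Q}h,h\rangle+\sum_{j>m}\Big(\frac\kappa2\lambda_j'^2-8k\varepsilon_jd_j^2\Big)+o(X^2).\tag{4.2}$$
*If $m=0$, then $\mathcal E\equiv0$. If $m\ge1$, then*
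$$t\mathcal E'=-8k^2\alpha_m\varepsilon_{m+1}d_{m+1}^2+O\Big(yX+\sum_{j\le m}\mathcal N_j\Big)+o(X^2).\tag{4.3}$$

**(d)** *If $\inf I_n\to\infty$ and $\sup_{I_n}\lambda_j=o(|I_n|)$, then $\int_{I_n}\mathcal N_j\,dt=o(|I_n|\sup_{I_n}X^2)$.*

*Proof.* **Parts (a) and (b).** We have
$$h_{tt}-\Delta h+r^{-2}(f(\Phi+h)-f(\Phi))=-\mathcal R(\Phi).\tag{4.4}$$
Pair with $Y_j$, and use $L_{Q_j}Y_j=0$, (2.1), (2.2) and (3.8):
$$M_j(\lambda)+\langle Y_j,h_{tt}\rangle=\lambda_j^{-1}O\big(\mathcal N_j+X^{5/2}+X(\lambda_j/t)^{3/2}\big).\tag{4.5}$$
The last term is absent if $m=0$.

Let $a_j=-2\kappa^{-1}\langle\partial_tY_j,h\rangle=O(|\lambda_j'|X)$. Orthogonality gives
$$\langle Y_j,h_{tt}\rangle=-2\langle\partial_tY_j,h_t\rangle-\langle\partial_t^2Y_j,h\rangle=\kappa a_j'+\langle\partial_t^2Y_j,h\rangle,\tag{4.6}$$
where
$$|\langle\partial_tY_j,h_t\rangle|\lesssim|\lambda_j'|X/\lambda_j,\qquad|\langle\partial_t^2Y_j,h\rangle|\lesssim(|\lambda_j''|+\lambda_j'^2/\lambda_j)X.$$

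For $j\le m$, deleting the inner bubbles changes (3.3) by $O(X^2/\lambda_j+\sum_{l>m}g_{jl}|z_l''|)$. Since $U$ is an exact solution, (3.6) gives
$$M_j=\kappa\Big(z_j''-\frac{\beta_j(\beta_j+1)}{t^2}z_j\Big)+O\Big(\frac{S_j}t+t^{-\delta}\sum_{l\le m}|z_l''|+\sum_{l>m}g_{jl}|z_l''|\Big).$$
For $j>m$, use (3.3), (3.4) and Lemma 2.1, with $\lambda_j/t\le X$ when $m\ge1$:
$$M_j=\kappa z_j''-\frac{8k^2}{\lambda_j}(\varepsilon_jd_j^2-\varepsilon_{j+1}d_{j+1}^2)+O\Big(\sum_{l\ne j}g_{jl}|z_l''|\Big)+o(X^2/\lambda_j).$$

Put $B_j=X/t$ for $j\le m$, and $B_j=X^2/\lambda_j$ for $j>m$. Then $g_{jl}B_l=o(B_j)$ for all $l\neq j$. So (4.5) and the first identity in (4.6) form a diagonally dominant system with these weights. It yields $|z_j''|\lesssim B_j$.

Set $b_j=z_j'+a_j$ and use the second identity in (4.6). This gives (a). For $j>m$ it gives
$$\lambda_jb_j'=\omega^2(\varepsilon_jd_j^2-\varepsilon_{j+1}d_{j+1}^2)+O(\mathcal N_j)+o(X^2).$$
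For $P_i=\sum_{j\ge i}\lambda_jb_j$ these terms telescope, proving (b).

**Part (d).** Let $B=\sum_{j>m}\iota_jQ_j$ and $\Psi=\Phi-B$. By (3.5),
$$\mathcal R(\Psi)=\sum_{j\le m}z_j''Y_j+O_{L^2}(y/t),\qquad\|r^2\mathcal R(\Psi)\|_\infty\lesssim X/t.\tag{4.7}$$
Moreover, $\mathcal R(\Phi)=\mathcal R(\Psi)+B_{tt}+r^{-2}I$, where
$$I=f(\Phi)-f(\Psi)-\sum_{j>m}\iota_jf(Q_j).$$
By (2.1), (2.2) and (3.8), $\|I\|_\infty\lesssim X^2$ and $\int|I|\,dr/r\lesssim X^{3/2}$. Also $\|r^2B_{tt}\|_\infty\lesssim X^2$. Thus (4.4) gives $r^2(h_{tt}+L_{Q_j}h)=o(X)$ on each annulus $r\approx\lambda_j$. Apply Lemma 2.2 with $Z=W$ and $q=h_t$.

**Part (c).** Let $w=B+h=\psi-\Psi$, and define
$$\mathcal E=\int\Big(\tfrac12w_t^2+\tfrac12w_r^2+\frac{V(\Psi+w)-V(\Psi)-f(\Psi)w}{r^2}\Big)r\,dr-(J-m)E(Q).$$
For $m=0$, this is $E(\psi)-JE(Q)=0$.

Expand in $h$. The linear term is $\int Ih\,dr/r=o(X^2)$. The kinetic and quadratic terms are those in (4.2). Put $A=\Psi-\Psi|_{r=0}$. By (2.3), the remaining term is
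$$E(B)-(J-m)E(Q)+\int\big[(f(B)-k^2B)A+O(A^2B^2)\big]\frac{dr}r,$$
where $E(B)$ is the static energy.

The integral is present only if $0<m<J$. In that case put $d=d_{m+1}$ and $\rho=r/\lambda_{m+1}$. By (3.8), $|A|+t|\Psi_t|\lesssim X^2(\rho^k+\rho^2)$. For fixed $\rho$,
$$A=-2\iota_md^2\rho^k+o(X^2),\qquad t\Psi_t=-2k\alpha_m\iota_md^2\rho^k+o(X^2).\tag{4.8}$$
Also $|B|\lesssim\min(1,\rho^{-k})$ and $\int A^2B^2\,dr/r\lesssim d^4|\log d|+X^2/t$. By dominated convergence and (2.4), the integral equals $-8k\varepsilon_{m+1}d^2+o(X^2)$. Lemma 2.1 applied to $B$ completes (4.2).

To differentiate $\mathcal E$, write it, up to a constant, as
$$E(\psi,\psi_t)-E(\Psi,\Psi_t)-\langle\Psi_t,w_t\rangle-\int\big(\Psi_rw_r+r^{-2}f(\Psi)w\big)\,r\,dr.$$
The first term is constant, and the others are $C^1$ at energy regularity. We obtain
$$\mathcal E'=-\langle\mathcal R(\Psi),w_t\rangle+\int\Psi_tN(w)\frac{dr}r,\qquad N(w)=f(\Psi+w)-f(\Psi)-f'(\Psi)w.$$
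For $j\le m$ we have $\langle Y_j,w_t\rangle=o(X)$. By (4.7), the first term is therefore $t^{-1}(O(yX)+o(X^2))$.

For the second term, use
$$N(w)=N(B)+O\Big(|h|\sum_{j>m}W_j+h^2\Big),\qquad t|\Psi_t|\lesssim\sum_{j\le m}W_j+\min(t^{-1},r^2/t^2).$$
The terms containing $h$ contribute $t^{-1}(O(\sum_{j\le m}\mathcal N_j)+o(X^2))$. Finally, $|N(B)|\lesssim B^2$, and $N(B)\to\iota_{m+1}(f(Q)-k^2Q)(\rho)$ for fixed $\rho$. So (4.8) and (2.4) give the main term of (4.3). ∎

From (4.2) and (2.5),
$$cX_{\rm in}^2\le\mathcal E+C\sum_{j>m,\ \varepsilon_j=1}d_j^2+o(X^2).\tag{4.9}$$

## 5. Classification for $k\ge3$

### 5.1. Convexity and the outermost bubble

**Lemma 5.1.** *In the setting of Proposition 4.1, let $t_n\to\infty$ and $0<\tau_n\le t_n/2$. Suppose $X\le e_n\to0$ on $[t_n-\tau_n,t_n+\tau_n]$. If $i>m$ is attractive and $\lambda_i(t_n)=o(\tau_ne_n)$, then $d_i(t_n)=o(e_n)$.*

*Proof.* Suppose $d_i(t_n)/e_n\to c>0$ along a subsequence. Put $\vartheta_n=\lambda_i(t_n)/e_n=o(\tau_n)$. The functions $\lambda_i(t_n+\vartheta_nx)/\lambda_i(t_n)$ are $1$-Lipschitz. A subsequence converges locally uniformly on $\mathbb R$ to some $\ell\ge0$ with $\ell(0)=1$.

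On this time scale $\lambda_{i-1}$ is asymptotically constant. Hence $d_i/e_n\to c\ell^{k/2}$, and $\ell$ is bounded. Since $\lambda_i(t_n)=o(\vartheta_n)$, parts (b) and (d) give $(\ell^2/2)''\ge\omega^2c^2\ell^k$ in distributions. So $\ell^2$ is bounded, convex and nonconstant on $\mathbb R$, which is impossible. ∎

**Lemma 5.2.** *$\lambda_1$ has a finite positive limit. Normalize this limit and $\iota_1$ to be $1$. Then $X=O(t^{-s_2})$ for $m=1$ and $U=Q$.*

*Proof.* First take $m=0$, and put $M=X^{1-2/k}/\lambda_1$. Suppose $tM$ is unbounded, and choose $t_n$ by Lemma 2.3. Let $\tau_n=A_n/M(t_n)$, with $A_n\to\infty$ sufficiently slowly.

Since $|(\log\lambda_1)'|\le X^{2/k}M$, the scale $\lambda_1$ is asymptotically constant on $|t-t_n|\le\tau_n$. Hence $X\lesssim X(t_n)$ there. At $t_n$,
$$\lambda_2=d_2^{2/k}\lambda_1\le X/M=o(\tau_nX).$$
Lemma 5.1 gives $d_i(t_n)=o(X(t_n))$ for all attractive $i$. This contradicts (4.9), since $\mathcal E=0$.

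Thus $|\lambda_1'|\le X\lesssim(\lambda_1/t)^{s_2}$. Since $\lambda_1'\to0$, we have $\lambda_1=o(t)$. So $(\log\lambda_1)'=o(1/t)$ and $\lambda_1=t^{o(1)}$. The same inequality now shows that $(\log\lambda_1)'$ is integrable.

After normalization, $X\lesssim t^{-s_2}$ and $|\lambda_1-1|+\lambda_2\lesssim t^{1-s_2}$. This is the claim for $m=1$. ∎

### 5.2. Improving the decay

From now on $m\ge1$, and we assume:

**(H$_m$)** The first $m$ signs are $(-1)^{j-1}$, and $U$ is an $m$-tower with $X=o(t^{-s_m})$ and $X=O(t^{-\sigma_0})$ for some $\sigma_0>1$.

By Proposition 4.1(a), $(z_j/t,b_j)$ solves a constant-coefficient system in $\log t$. Its eigenvalues are $\beta_j$ and $-\beta_j-1$, and its source is $O(S_j)$. Integrating the first eigencomponent from infinity gives
$$y_j(t)\lesssim t^{-\beta_j-1}+S_j(t)+\int_T^t\Big(\frac\tau t\Big)^{\beta_j+1}S_j\frac{d\tau}\tau+\int_t^\infty S_j\frac{d\tau}\tau.\tag{5.1}$$
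The same diagonalization gives the following statement.

**(M)** Suppose $S_j=O(t^{-\sigma'})$ with $\sigma'>\sigma>0$. If $\beta_j+1>\sigma$, then $y_j=o(t^{-\sigma})$. If $\beta_j+1\le\sigma$, then $\lim t^{\beta_j}z_j$ exists, and $y_j=o(t^{-\sigma})$ when this limit is zero.

For $m<J$, write $s=s_{m+1}$ and $v=\lambda_{m+1}/\bar\lambda_{m+1}$. Then
$$\lambda_{m+1}/t\approx t^{-s}v,\qquad d_{m+1}\approx t^{-s}v^{k/2}.\tag{5.2}$$
Call stage $m$ *degenerate* if $m=J$, or $\varepsilon_{m+1}=-1$, or $v\to0$. This does not depend on the choice of $U$.

**Lemma 5.3.** *Let $\sigma>\sigma_0$. Suppose that for each $j\le m$, either $y_j=O(t^{-\sigma})$ or $\sigma<\beta_j+1$. Suppose also that $\sigma\le s_{m+1}$ or that the stage is degenerate. Then $X=O(t^{-\sigma})$.*

*Proof.* Otherwise, take $\eta_n\downarrow0$ and put
$$K_n=\sup_{t\ge T}\frac{X(t)}{t^{-\sigma}+\eta_nt^{-\sigma_0}}\to\infty,\qquad E_n(t)=K_n(t^{-\sigma}+\eta_nt^{-\sigma_0}).$$
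Choose $t_n$ with $X(t_n)\ge E_n(t_n)/2$. Then $t_n\to\infty$ and $E_n(t_n)\to0$. We show that $X=o(E_n)$ uniformly on $[t_n,\infty)$, a contradiction.

First, $y=o(E_n)$. This is immediate when $y_j=O(t^{-\sigma})$. When $\sigma<\beta_j+1$, it follows from (5.1) and $S_j=o(X)$.

Next, $d_i=o(E_n)$ for every attractive $i>m$. There are three cases.

- If $i\ge m+2$, then $\lambda_i=o(\lambda_{m+1})=o(tE_n)$. Apply Lemma 5.1 with $\tau=t/2$.
- If $i=m+1$ and $\sigma\le s$, then $t^sE_n\ge K_n$. By (5.2), $v\lesssim(t^sE_n)^{2/k}=o(t^sE_n)$. So $\lambda_i=o(tE_n)$, and Lemma 5.1 applies again.
- If $i=m+1$ and $v\to0$, then (5.2) gives $d_i=o(X)$.

Integrate (4.3) from infinity, using Proposition 4.1(d) on dyadic intervals. If $\varepsilon_{m+1}=-1$, the main term has the favorable sign. In all cases $\mathcal E\le o(E_n^2)$, so (4.9) gives $X_{\rm in}=o(E_n)$.

Finally, for $j>m$, we have $\lambda_j(t)\le\int_t^\infty|\lambda_j'|=o(tE_n)$, because $\sigma_0>1$. ∎

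**Lemma 5.4.** *If $X=O(t^{-N})$ for every $N$, then $m=J$ and $\psi=U$ for large $t$.*

*Proof.* Suppose $X$ does not vanish identically near infinity. Let
$$X^*(t)=\max_{\tau\ge t}X(\tau),\qquad I(t)=\int_t^\infty X^*,\qquad M=X^*/I=-(\log I)'.$$
Since $I$ decays faster than every power, $tM$ is unbounded. Take $t_n$ from Lemma 2.3, and put $\tau_n=1/M(t_n)=o(t_n)$ and $e_n=X^*(t_n)$.

Then $X\lesssim e_n$ on $[t_n-\tau_n,\infty)$. Since $I(t_n)=\tau_ne_n$, we have $X(t_n')=e_n$ for some $t_n'\in[t_n,t_n+\tau_n]$.

Integrate from infinity the bounds $|z_j'|\le X$, $|z_j''|\lesssim X/t$ for $j\le m$, and $|\mathcal E'|\lesssim X^2/t$. At $t_n'$ this gives
$$|z|\lesssim\tau_ne_n,\qquad y=o(e_n),\qquad\mathcal E=o(e_n^2).$$
By (5.2), $d_{m+1}=o(X)$. By Lemma 5.1, $d_i(t_n')=o(e_n)$ for attractive $i\ge m+2$. So (4.9) gives $X(t_n')=o(e_n)$, a contradiction.

Thus $X=0$ for large $t$. This forces $m=J$ and $\psi=U$. ∎

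### 5.3. The next bubble

**Lemma 5.5.** *Suppose $m<J$, $\varepsilon_{m+1}=1$, $X=O(t^{-s})$ and $y=o(t^{-s})$. Then either $v\to0$, or $v\to1$ and*
$$|\lambda_{m+1}'-\bar\lambda_{m+1}'|+\|h\|_H+\|h_t\|+\sum_{j\ge m+2}(d_j+|\lambda_j'|)=o(t^{-s}).\tag{5.3}$$

*Proof.* Write $\lambda,d,\alpha$ for $\lambda_{m+1},d_{m+1},\alpha_{m+1}$. By Lemma 5.1, $d_i=o(t^{-s})$ for attractive $i\ge m+2$. Hence Proposition 4.1(c),(d) gives
$$\frac\kappa2\lambda'^2+R=8kd^2+8k^2\alpha_m\int_t^\infty d^2\frac{d\tau}\tau+o(t^{-2s}),\tag{5.4}$$
where
$$R=\tfrac12\|h_t\|^2+\tfrac12\langle L_{\mathcal Q}h,h\rangle+\sum_{j\ge m+2}\Big(\frac\kappa2\lambda_j'^2+8kd_j^2\Big)\ge0.$$

*Scaling limits.* Let $t_n\to\infty$. Along a subsequence, $t_n^\alpha\lambda(t_nx)\to\ell(x)$ locally uniformly for $x>0$, with $0\le\ell\lesssim x^{-\alpha}$. Also
$$t_n^{2s}d^2(t_nx)\to D(x):=(\ell(x)/\bar\lambda_m(x))^k.$$
Since $|P_{m+1}'|\lesssim t^{-2s}$, the rescaled $P_{m+1}$ converge locally uniformly. So the rescaled $\lambda'$ converge to $\ell'$ wherever $\ell>0$.

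On that set $\ell$ is locally $C^{1,1}$, and parts (b) and (d) give $\ell\ell''\ge\omega^2D$. Consequently $\ell$ is convex and nonincreasing. If $\ell\not\equiv0$, then $\{\ell>0\}=(0,x_*)$ for some $x_*\le\infty$, and $\ell'<0$ there.

Multiply the inequality by $-\ell'/\ell$ and integrate, using $D'=kD(\ell'/\ell+\alpha_m/x)$:
$$\frac\kappa2\big(\ell'(x)^2-\ell'(x_*-)^2\big)\ge8kD(x)+8k^2\alpha_m\int_x^\infty D\frac{d\tau}\tau .$$
Compare this with (5.4). Equality must hold throughout, $\ell'(x_*-)=0$, and the rescaled $R$ tends to zero on $(0,x_*)$. So $\ell''=\omega^2\ell^{k-1}\bar\lambda_m^{-k}$ there, and ODE uniqueness forces $x_*=\infty$.

Write $\ell=\bar\lambda_{m+1}(x)\,\nu(\log x)$. Every scaling limit thus gives a bounded solution on $\mathbb R$, either zero or positive, of
$$\nu''-(2\alpha+1)\nu'=\alpha(\alpha+1)(\nu^{k-1}-\nu).\tag{5.5}$$

*Convergence of $v$.* Choose $t_n$ realizing $\limsup v$. Then $\nu$ has a maximum at $0$, so $\limsup v\le1$.

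If $0<\nu(0)<1$, then $\nu'(0)>0$. Otherwise (5.5) makes $\nu$ concave and decreasing until it reaches zero. Therefore, for each $c\in(0,1)$, we have $v'(t)>0$ at all sufficiently late times with $v(t)=c$. So $v$ is eventually on one side of each such level, and $v$ converges.

The limit is an equilibrium of (5.5), hence $0$ or $1$. If it is $1$, every scaling limit is $\bar\lambda_{m+1}$. The convergence of the rescaled $\lambda'$ and $R$ then gives (5.3). ∎

### 5.4. The induction

**Proposition 5.6.** *Assume (H$_m$). Apply to $U$, in increasing order and with suitable coefficients, the modes $i$ with $s_m<\beta_i+1\le s_{m+1}$. If $m=J$, use all $i\le J$ with $\beta_i+1>s_J$. For the resulting tower:*

- *if $m=J$, it equals $\psi$;*
- *if $m<J$, its extension satisfies (H$_{m+1}$).*

These modes satisfy $2\le i\le m$, since $\beta_1+1=s_1$ and $\beta_i+1>s_i$ for $i\ge2$.

*Proof.* Consider the property

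**(I$_\sigma$)** $X=O(t^{-\sigma})$, and $z_j=o(t^{-\beta_j})$ for every $j\le m$ with $\beta_j+1\le\sigma$.

It holds for some $\sigma$ slightly larger than $s_m$, with no $\beta_j+1$ in $(s_m,\sigma]$. For $m=1$, this is part of (H$_1$). For $m\ge2$, we have $S_j=O(t^{-s_m-\delta})$ for $j<m$, and $\beta_m+1>s_m$. So (M) and Lemma 5.3 apply.

Suppose (I$_\sigma$) holds. Then $S_j=O(t^{-\sigma-2\eta})$, with a small $\eta>0$ that can be kept fixed as $\sigma$ increases. Let $\sigma<\sigma'\le\sigma+\eta$. At most one number $\beta_i+1$ lies in $(\sigma,\sigma']$.

If there is one, let $c=\lim t^{\beta_i}z_i$, which exists by (M). Replace $U$ by its modification with mode $(i,c)$. By (4.1), we still have $X=O(t^{-\sigma})$, and each $\lambda_j$ changes by only $O(t^{-\sigma})$. So now $z_j=o(t^{-\beta_j})$ whenever $\beta_j+1\le\sigma'$.

In either case, (M) gives $y=o(t^{-\sigma'})$. Lemma 5.3 then gives (I$_{\sigma'}$), provided $\sigma'\le s_{m+1}$ or the stage is degenerate.

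At a degenerate stage, we can continue indefinitely, changing $U$ only finitely often. Lemma 5.4 gives $m=J$ and $\psi=U$.

Thus a stage $m<J$ is not degenerate. We reach (I$_{s_{m+1}}$), and (M) gives $y=o(t^{-s_{m+1}})$. Lemma 5.5 gives $v\to1$ and (5.3). Proposition 3.4 and (4.1) then give (H$_{m+1}$) for the extension. ∎

**Proof of Theorem 1.** Fix one choice of each operation in Proposition 3.4. Give the extension to $j$ bubbles the rate $s_j$, and mode $i$ the rate $\beta_i+1$. Starting from $Q$, perform the $J-1$ extensions and the modes $(i,c_i)$, $2\le i\le J$, in increasing order of rate. In case of a tie, apply the mode first. Call the result $U^c$.

Property 1 holds for every tower. Every operation after mode $i$ changes $\mu_i$ by $o(t^{-\beta_i})$ and $u$ by $O(t^{-\beta_i-1})$ in $H$. This proves property 2.

Lemma 5.2 and Proposition 5.6 prove the existence assertion in property 3. The parameters $n,\iota,a$ are determined by the limit $n\pi+\iota Q_a$ of $\psi(t)$ on $r>0$. If $c\ne c'$ first differ at $i$, property 2 gives $\|U^c-U^{c'}\|_H\gtrsim t^{\alpha_i-\beta_i}$. So $c$ is unique. ∎

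**Proof of Theorem 2 for $k\ge3$.** Take $J=2$. By Theorem 1, each translate $U^0(t-t_0)$ equals some $U^c$. Property 2 and (3.8) give $\|u^c(t)-u^0(t-t_0)\|_H=O(t^{-2})$. Hence
$$\mu_2^c(t)/\mu_2^0(t-t_0)=1+O(t^{-2}).$$
Since $\beta_2=\alpha_2+1$, this forces $c=\alpha_2\gamma_2t_0$. So every $U^c$ is a translate of $U^0$. Theorem A completes the proof. ∎

## 6. The threshold for $k=2$

Here $\kappa=2\pi$ and $\omega=4/\sqrt\pi$. Put $\|g\|_S=(\int g^6r^{-3}dr)^{1/6}$, so that $\|g_1g_2g_3/r^2\|\le\prod\|g_i\|_S$. We use the following facts from [JL1, §2].

- The equation $g_{tt}+L_0g=F$ satisfies the Strichartz estimate in $L^3_tS$, for data in $H\times L^2$ and $F\in L^1_tL^2$.
- Solutions in $H\times L^2$ belong locally in time to $L^3_tS$.
- A bounded sequence in $H\times L^2$ has a profile decomposition in which the energy decouples. If all nonlinear profiles scatter in both directions, the corresponding solutions are uniformly bounded in $L^3_tS$, and hence in $H\times L^2$.

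### 6.1. Existence

Suppose every threshold solution scatters in both directions. Solutions of smaller energy do so by the threshold theorem [JL1, Theorem 1.1].

By Lemma 2.1, $E(Q-Q_{1/n})<2E(Q)$ for large $n$. Choose velocities that bring the energy to exactly $2E(Q)$. Each resulting solution scatters, so at some late time its $H\times L^2$ norm is bounded independently of $n$.

Apply the profile decomposition at these times. All profiles have energy at most $2E(Q)$, so a subsequence of the solutions is bounded in $H$ uniformly for all times. This contradicts $\|Q-Q_{1/n}\|_H\to\infty$. By Theorem A, a two-bubble exists.

### 6.2. Equations

Let $\psi$ be a forward two-bubble, normalized so that its outer bubble tends to $Q$. We use the following estimates from [JL1] (the Modulation Lemma, Modulation Control Part 1, and Steps 1–2 of the proof of the Main Theorem). There are scales $\lambda_*,\mu_*$ with
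$$\|\psi-Q_{\mu_*}+Q_{\lambda_*}\|_H+\|\psi_t\|+|\lambda_*'|+|\mu_*'|\lesssim\lambda_*,\qquad\lambda_*(\tau)\lesssim e^{-c(\tau-t)}\lambda_*(t)\quad(\tau\ge t).$$
In particular, $|\mu_*-1|\lesssim\lambda_*$.

Fix $Z\in C_c^\infty(0,\infty)$ with $\langle Z,W\rangle=1$. Put
$$\mathcal Q=Q-Q_\lambda,\qquad L=L_{\mathcal Q},\qquad Y=-\lambda^{-1}W_\lambda,\qquad \mathsf Z=-\lambda^{-1}Z_\lambda,$$
and let $\partial$ denote $\partial_\lambda$. We can choose $\lambda\sim\lambda_*$ and $b$ so that
$$\psi=\mathcal Q+g,\qquad\psi_t=bY+q,\qquad\langle\mathsf Z,g\rangle=\langle Y,q\rangle=0.$$
Then $G:=\|g\|_H+\|q\|\lesssim\lambda$ and $|b|\lesssim\lambda$.

Let $\Theta(\lambda)=E(\mathcal Q)-2E(Q)$, and put
$$I=r^{-2}\big(f(\mathcal Q)-f(Q)+f(Q_\lambda)\big),\qquad N=r^{-2}\big(f(\mathcal Q+g)-f(\mathcal Q)-f'(\mathcal Q)g\big).$$
The equation and the constraints give
$$g_t=q+(b-\lambda')Y,\qquad q_t+Lg=-b'Y-b\lambda'\partial Y-I-N,\tag{6.1}$$
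$$\lambda'=\frac{b+\langle\mathsf Z,q\rangle}{1-\langle\partial\mathsf Z,g\rangle},\qquad\kappa b'=-\partial\Theta+\lambda'\langle\partial Y,q\rangle-\langle LY,g\rangle-\langle Y,N\rangle.\tag{6.2}$$
With $\chi=\chi(r)$, direct integration gives
$$\|I\|+\|(1-\chi)Y\|\lesssim\lambda,\qquad\|\chi Y\|_{L^1}+\|LY\|_{L^1}\lesssim\lambda|\log\lambda|.$$
These bounds persist under $\lambda\partial$. In particular, $|\lambda'|+|b'|\lesssim\lambda$.

Define the corrected variables
$$\zeta=\lambda+\kappa^{-1}\langle\chi Y,g\rangle,\qquad\hat b=b-\kappa^{-1}b\langle\chi\partial Y,g\rangle.$$
Differentiation gives
$$\kappa(\zeta'-b)=\lambda'\langle\chi\partial Y,g\rangle-\langle(1-\chi)Y,g_t\rangle,$$
$$\begin{aligned}\kappa\hat b'={}&-\partial\Theta+(\lambda'-b)\langle\partial Y,q\rangle-\langle Y,N\rangle-\langle LY,g\rangle\\&-b'\langle\chi\partial Y,g\rangle-b\lambda'\langle\chi\partial^2Y,g\rangle+b\langle(1-\chi)\partial Y,g_t\rangle.\end{aligned}$$
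Put $\mathcal N=\int W_\lambda g^2\,dr/r+G|\langle\mathsf Z,q\rangle|$. By Lemma 2.1,
$$\zeta'=\hat b+R_1,\quad\hat b'=\omega^2\zeta+R_2,\qquad|R_1|+|R_2|\lesssim\lambda^{-1}\mathcal N+|\log\lambda|(\lambda G+\lambda^3).\tag{6.3}$$

### 6.3. Refined asymptotics

Let $\sigma=15/8$. We claim that $G\lesssim\lambda^\sigma$.

Put $\mathcal H=16\zeta^2-\frac\kappa2\hat b^2$. Expanding $E(\psi)=2E(Q)$, and using (6.3), we get
$$2\mathcal H=\|q\|^2+\langle Lg,g\rangle+O\big(|\log\lambda|(\lambda^2G+\lambda^4)\big),\qquad|\mathcal H'|\lesssim\mathcal N+|\log\lambda|(\lambda^2G+\lambda^4).$$

For $0<\eta<1$, let $K\ge1$ be least such that $G\le\mathsf e:=K(\lambda^\sigma+\eta\lambda)$ on $[T,\infty)$. The following bounds are uniform in $\eta$.

Since $\lambda^2=o(\mathsf e)$, Lemma 2.2 applies to (6.1) on unit intervals. It gives $\int_t^{t+1}\mathcal N=o(\mathsf e(t)^2)$. The function $\mathsf e$ decays exponentially, so summation gives $\mathcal H=o(\mathsf e^2)$. Therefore
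$$\|q\|^2+\langle Lg,g\rangle=o(\mathsf e^2).\tag{6.4}$$

The second bound in (2.5) gives $\|q\|=o(\mathsf e)$. Since $\langle Z,Y\rangle=O(\lambda)$, (6.1) gives $\langle Z,g\rangle'=o(\mathsf e)$, and so $\langle Z,g\rangle=o(\mathsf e)$. The first bound in (2.5) now gives $G=o(\mathsf e)$. Thus $K$ is bounded independently of $\eta$, proving the claim.

Now $R_1,R_2=O(\lambda^2)$. Integrating the equation for $\hat b+\omega\zeta$ from infinity gives $\zeta'=-\omega\zeta+O(\lambda^2)$. So $e^{\omega t}\zeta$ has a positive limit. After a time translation,
$$\lambda=e^{-\omega t}+O(e^{-2\omega t}),\qquad b=-\omega e^{-\omega t}+O(e^{-2\omega t}),\qquad G\lesssim e^{-\sigma\omega t}.\tag{6.5}$$

### 6.4. Uniqueness

Let $\psi$ and $\tilde\psi$ both satisfy (6.5). Put
$$h=g-\tilde g,\quad p=q-\tilde q,\quad y=|\lambda-\tilde\lambda|+|b-\tilde b|,\quad X=y+\|h\|_H+\|p\|.$$
Let $K=\sup_{t\ge T}e^{\sigma\omega t}X<\infty$ and $\mathsf e=Ke^{-\sigma\omega t}$. We show that $X=o(\mathsf e)$ uniformly on $[T,\infty)$ as $T\to\infty$. This forces $K=0$.

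*The parameters.* Using (6.1) and (6.2), regard $R_1$, $R_2$, $\zeta-\lambda$ and $\hat b-b$ as functions of $(\lambda,b,g,q)$. Consider them on the convex set
$$\lambda\approx e^{-\omega t},\qquad|b|\lesssim e^{-\omega t},\qquad G\lesssim e^{-\sigma\omega t}.$$
The formulas in §6.2 show that their Lipschitz constants there are $O(G/\lambda+\lambda|\log\lambda|)=O(\lambda^{7/8})$. Subtract the two systems (6.3) and integrate from infinity, which is allowed since $\sigma>1$. This gives
$$y\lesssim\lambda^{7/8}\mathsf e.\tag{6.6}$$

*The equations for the difference.* By (6.2), $\lambda'-\tilde\lambda'=\langle\mathsf Z,p\rangle+o(\mathsf e)$ and $b'-\tilde b'=O(\mathsf e)$. Subtracting (6.1) gives
$$h_t=p+cY+F_1,\qquad p_t+Lh=-(b'-\tilde b')Y-\langle\mathsf Z,p\rangle\,b\,\partial Y+F_2+F_3,$$
where $c=O(\mathsf e)$ and
$$\|F_1\|_H+\|F_1\|+\|F_2\|\lesssim\lambda^{-1/8}y+o(\mathsf e)=o(\mathsf e),\qquad|F_3|\lesssim r^{-2}(g^2+\tilde g^2)|h|.$$
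The factor $\lambda^{-1/8}$ comes from $F_1=(\tilde b-\tilde\lambda')(Y-\tilde Y)$ and from $(L-\tilde L)\tilde g$. Both have size $O(y\tilde G/\lambda^2)$.

On a time interval of length $\lambda(t)$, apply the Strichartz estimate to (6.1). Treat $(L-L_0)g=O_{L^2}(G/\lambda)$ as a source. This gives $\|g\|_{L^3S}\lesssim\lambda+\|g\|_{L^3S}^3$. By continuity, $\|g\|_{L^3S}\lesssim\lambda$, and likewise for $\tilde g$. The same estimate for the difference gives $\|h\|_{L^3S}\lesssim\mathsf e$. Summing over $O(1/\lambda)$ such intervals,
$$\int_t^{t+1}\|F_3\|\lesssim\lambda\,\mathsf e.$$

*The energy.* We have
$$|\langle Y,p\rangle|+\lambda^{-1}|\langle\mathsf Z,h\rangle|\lesssim y\tilde G/\lambda=o(\mathsf e),\qquad\langle Lh,Y\rangle=o(\mathsf e).$$
Therefore
$$\Big|\frac d{dt}\big(\|p\|^2+\langle Lh,h\rangle\big)\Big|\lesssim\int W_\lambda h^2\frac{dr}r+\mathsf e\,|\langle\mathsf Z,p\rangle|+\mathsf e\,\|F_3\|+o(\mathsf e^2).$$
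Lemma 2.2 applies to $(h,p)$. So the integral of the right side over $[t,t+1]$ is $o(\mathsf e^2)$. Summing gives $\|p\|^2+\langle Lh,h\rangle=o(\mathsf e^2)$.

The argument following (6.4) now gives $\|p\|+\|h\|_H=o(\mathsf e)$. With (6.6), this proves $X=o(\mathsf e)$, so $\psi=\tilde\psi$. Together with §6.1 and Theorem A, this proves Theorem 2 for $k=2$. ∎

## References

[DM] T. Duyckaerts, F. Merle, *Dynamics of threshold solutions for energy-critical wave equation*, Int. Math. Res. Pap. (2008).

[HK] S. Hwang, K. Kim, *Construction of infinite time bubble tower solutions to critical wave maps equation*, arXiv:2603.01793.

[J] J. Jendrej, *Construction of two-bubble solutions for energy-critical wave equations*, Amer. J. Math. 141 (2019); arXiv:1602.06524.

[JL1] J. Jendrej, A. Lawrie, *Two-bubble dynamics for threshold solutions to the wave maps equation*, Invent. Math. 213 (2018); arXiv:1706.00089.

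[JL2] J. Jendrej, A. Lawrie, *An asymptotic expansion of two-bubble wave maps in high equivariance classes*, Anal. PDE 15 (2022); arXiv:2003.05829.

[JL3] J. Jendrej, A. Lawrie, *Uniqueness of two-bubble wave maps in high equivariance classes*, Comm. Pure Appl. Math. 76 (2023); arXiv:2003.05835.

[JL4] J. Jendrej, A. Lawrie, *Soliton resolution for energy-critical wave maps in the equivariant case*, J. Amer. Math. Soc. 38 (2025).

[JL5] J. Jendrej, A. Lawrie, *Classification of kink clusters for scalar fields in dimension 1+1*, arXiv:2412.16274.

[KM] K. Kim, F. Merle, *On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation*, Comm. Pure Appl. Math. (2025).

[KST] J. Krieger, W. Schlag, D. Tataru, *Renormalization and blow up for charge one equivariant critical wave maps*, Invent. Math. 171 (2008).

[PQS] P. Poláčik, P. Quittner, P. Souplet, *Singularity and decay estimates in superlinear problems via Liouville-type theorems, I*, Duke Math. J. 139 (2007).

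[R] C. Rodriguez, *Threshold dynamics for corotational wave maps*, Anal. PDE 14 (2021); arXiv:1809.01745.

[RS] M. Reed, B. Simon, *Methods of Modern Mathematical Physics III: Scattering Theory*, Academic Press, 1979.
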